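\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\hC{\widehat{\mathbb{C}}}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Wid}{Wid}
\DeclareMathOperator{\FillRad}{FillRad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Area of balls in large surfaces]{Sharp bounds on the area of balls in large surfaces of finite genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,g)$ be a complete surface. We bound from below the mean area of the balls of radius $R$ with respect to the energy measure of any holomorphic function. Applied to Cauchy transforms, this shows that a planar surface whose $R$-balls have area at most $(1-\delta)\pi R^2$ has Urysohn width at most $CR/\sqrt{\delta}$. Both $\pi$ and the exponent of $\delta$ are optimal. It follows that Gromov's conjecture on the volume of balls in manifolds of infinite filling radius holds for all surfaces of finite genus, in particular for all uniformly contractible surfaces.
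\end{abstract}

\maketitle

\section{Introduction}

Call a complete Riemannian manifold $(M^n,g)$ {\sl large} when its filling radius $\FillRad(M)$, in the sense of \cite{Gr1}, is infinite, and set
$$V_M(R)=\sup_{x\in M}{\rm Vol}\,B_x(R).$$
The basic examples are the {\sl uniformly contractible} manifolds, in which every ball of radius $r$ contracts inside a concentric ball whose radius depends only on $r$ (see \cite{Gr1,Gr2}). M.~Gromov conjectured in \cite{Gr2} that every large manifold satisfies
\begin{equation}\label{conj}
V_M(R)\geq\omega_nR^n\qquad\text{for all }R>0,
\end{equation}
where $\omega_n$ is the volume of the Euclidean unit ball (see also the introduction of \cite{Gu1}). We study this conjecture in dimension $2$. All our surfaces are smooth, connected and without boundary.

L.~Guth \cite{Gu1} proved \eqref{conj} with a small constant in place of $\omega_n$, and later replaced the filling radius by the Urysohn width \cite{Gu2}. Generalizations, shorter proofs and better constants are given in \cite{LLNR,Pa,Na}, but none of them reaches $\omega_n$, even for $n=2$. The exact constant matters because it is the only one that detects curvature when $R$ tends to $0$.

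The closest earlier result is due to O.~Chodosh and N.~Vikman \cite{CV}. They recently proved \eqref{conj} for the universal cover of a Riemannian $2$-torus, together with its sharp analogue for closed surfaces of hyperbolic type, by bounding an average of the areas of balls (see \cite{Li} for a systolic consequence and \cite{KS} for graphs). These theorems concern surfaces with a compact quotient. A general large surface has no symmetry, and there is no obvious finite measure over which to average.

Our construction resembles an idea of E.~Aubry \cite{Au}. To estimate means on a ball of a Riemannian cover, he replaces the ball by a star-shaped set that covers the base with constant multiplicity, so that the means on this set can be computed exactly. We have no covering map, but any holomorphic function $F$ provides a substitute. Let $T_x\subset B_x(R)$ be the star-shaped set swept out by those lifts through $F$ of straight segments which start at $x$ and have length less than $R$. When $x$ varies, these lifts cover the domain of $F$ with constant weighted multiplicity (see formula \eqref{mult}). This leads to the following lemma.

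\begin{lemma}\label{Fund}
Let $(M,g)$ be a complete oriented surface, $U\subset M$ an open set and $R>0$. Let $F:U\to\C$ be holomorphic and let $\mu$ be the pull-back by $F$ of the Euclidean area form. Assume that $\mu(U)<\infty$. Then for any bounded $1$-Lipschitz function $\varphi\geq0$ on $M$ that vanishes at all points at distance less than $R$ from $M\setminus U$, we have
$$\int_U\frac{\Area B_x(R)}{\pi R^2}\,\varphi(x)^2\,d\mu(x)\geq\int_U\varphi^2\,d\mu-\frac25R^2\mu(U).$$
\end{lemma}

The lemma plays the role of a Bochner formula at scale $R$. Two features will be used. The function $F$ is arbitrary and need only be defined locally. Moreover, the cut-off $\varphi$ costs only $R^2\mu(U)$, where a direct estimate would lose a term of order $R\int\varphi\,d\mu$.

\subsection{Bound on the width}

The Urysohn $1$-width $\Wid(M)$ is the infimum of the numbers $W$ such that $M$ has a cover by open sets of diameter at most $W$, no three of which have a common point. For a complete surface we have $\FillRad(M)\leq\Wid(M)$ by \cite[Appendix 1]{Gr1}. A surface is {\sl planar} if it is diffeomorphic to an open subset of the sphere, possibly the whole sphere.

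\begin{theorem}\label{Width}
Let $(M,g)$ be a complete planar surface, $R>0$ and $0<\delta<1$. If $V_M(R)\leq(1-\delta)\pi R^2$, then
$$\Wid(M)\leq5\cdot10^4\,\frac{R}{\sqrt\delta}.$$
\end{theorem}

For $k>0$, let $A_k(R)$ be the area of a ball of radius $R$ in the round sphere of curvature $k$. The exponent of $\delta$ gives a bound of Bonnet type that does not depend on the scale.

\begin{corollary}\label{Bonnet}
Let $(M,g)$ be a complete planar surface and $k>0$. If $V_M(R)\leq A_k(R)$ for some $R>0$, then $\FillRad(M)\leq\Wid(M)\leq3\cdot10^5/\sqrt k$.
\end{corollary}

\begin{remark}
Conjecture 1 of \cite{Gu1} predicts that $V_M$ is bounded from below by the corresponding function of the round sphere with the same filling radius. For planar surfaces, Corollary \ref{Bonnet} proves this at all radii once the comparison sphere is shrunk by an absolute factor. We have not tried to optimize this factor.
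\end{remark}

\subsection{Bounds on the area of balls}

A surface has {\sl finite genus} if it is the connected sum of a closed surface, orientable or not, and of a planar surface. It may have infinitely many ends.

\begin{theorem}\label{Main}
Let $(M,g)$ be a complete surface of finite genus. If $M$ is large, or more generally if $\Wid(M)=\infty$, then for every $R>0$ we have
$$V_M(R)\geq\limsup_{x\to\infty}\Area B_x(R)\geq\pi R^2.$$
\end{theorem}

A uniformly contractible surface is a large plane. So {\em in dimension $2$, conjecture \eqref{conj} holds for all uniformly contractible manifolds}.

In Guth's definition of macroscopic scalar curvature \cite{Gu3}, the balls are measured in the universal cover $\widetilde M$. With that convention, no assumption on the genus is needed.

\begin{theorem}\label{Cover}
Let $(M,g)$ be any complete surface. If $\pi_1(M)$ is infinite, or if $M$ is large, then $V_{\widetilde M}(R)\geq\pi R^2$ for every $R>0$.
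\end{theorem}

For closed surfaces this is contained in \cite{CV}.

\subsection{Remarks on the hypotheses}

The Euclidean plane shows that $\pi$ is optimal in all three theorems. The unit sphere satisfies the hypothesis of Theorem \ref{Width} with $\delta\sim R^2/12$ when $R\to0$, so the exponent of $\delta$ is optimal too. The width cannot be replaced by the diameter, as a long and thin cylinder with two caps shows.

The supremum in Theorem \ref{Main} need not be attained. The graph of $\sqrt{1+|z|^2}$ over $\C$ is bi-Lipschitz to the plane, hence large. Its curvature is positive, so each of its $R$-balls has area less than $\pi R^2$.

Lemma \ref{Fund} holds in any genus, but Sections \ref{Sspheres} and \ref{Swidth} use planarity. We do not prove \eqref{conj} for the balls of $M$ itself when the genus is infinite, and we prove nothing in dimension $n\geq3$.

\section{Proof of Lemma \ref{Fund}}

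We decompose the integrals along the preimages of straight lines, and then prove an inequality in one variable. Averaging over the geodesics of a conformal metric of constant curvature goes back to Loewner's torus inequality and to A.~Katok \cite{Ka}. For a periodic metric, with $F(z)=z$ and no cut-off, the computation below gives an averaged bound of the kind proved in \cite{CV}, and we claim no novelty in that case.

After dividing $g$ by $R^2$ and $\varphi$ by $R$, which does not change $\mu$, we may assume that $R=1$.
\medskip

\noindent{\bf Notations.} Let $h$ be the operator norm of $dF$, so that $d\mu=h^2dv_g$, and let $U^*=\{h>0\}$. For $x\in U^*$, let $T_x$ be the set of the points $y\in U^*$ such that the segment $[F(x),F(y)]$ lifts through $F$ to a path in $U^*$ from $x$ to $y$ of length less than $1$. We have $T_x\subset B_x(1)$. Since $F$ is a local diffeomorphism on $U^*$, the set of the pairs $(x,y)$ with $y\in T_x$ is open.

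For $\theta\in[0,\pi)$ and $p\in\R$, consider the line $\lambda_{\theta,p}=\{z:{\rm Im}(e^{-i\theta}z)=p\}$. We call it {\em regular} if it contains no critical value of $F$. The critical values form a countable set, so for each $\theta$ almost every line is regular. An {\em arc} is a connected component of the preimage of a regular line. We write $\int d\gamma$ for the operation that sums over the arcs lying above $\lambda_{\theta,p}$ and then integrates with respect to $dp\,d\theta$.
\medskip

An arc is a $1$-dimensional submanifold, closed in $U$, on which $F$ is a local diffeomorphism to a line. Hence it is not a circle and $F$ is injective on it. We parametrize it by arc length, $\gamma:I\to U$, where $I$ is an open interval, and we write $h(s)$, $\varphi(s)$ for $h(\gamma(s))$, $\varphi(\gamma(s))$. Then
$$|F(\gamma(t))-F(\gamma(s))|=\tau(s,t),\qquad\text{where }\tau(s,t)=\Bigl|\int_s^th\Bigr|.$$
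At a finite end of $I$, the curve $\gamma$ has a limit because $M$ is complete. This limit is not in $U$, because the arc is a closed submanifold of $U$. So $\varphi(s)=0$ when $s$ is at distance less than $1$ from $\R\setminus I$.

The gradient of ${\rm Im}(e^{-i\theta}F)$ has norm $h$. By the coarea formula, every Borel function $f\geq0$ on $U$ satisfies
\begin{equation}\label{one}
\int d\gamma\int_If(s)h(s)\,ds=\pi\int_Uf\,d\mu.
\end{equation}
For pairs of points of the plane we have the classical formula $dz\,dz'=|\xi-\xi'|\,d\xi\,d\xi'\,dp\,d\theta$, where $\xi,\xi'$ are the abscissae of $z,z'$ on the line $\lambda_{\theta,p}$ through them \cite[Ch.~4]{Sa}. We pull it back by the local diffeomorphism $F\times F$ of $U^*\times U^*$, with $d\xi=h\,ds$. Two points $x,y$ above a regular line satisfy $y\in T_x$ exactly when they lie on the same arc and their parameters differ by less than $1$. So every Borel function $G\geq0$ satisfies
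\begin{equation}\label{two}
\int_{U^*}\int_{T_x}G\,d\mu(y)\,d\mu(x)=\int d\gamma\iint_{\substack{s,t\in I\\|s-t|<1}}G\bigl(\gamma(s),\gamma(t)\bigr)\,\tau(s,t)h(s)h(t)\,ds\,dt.
\end{equation}

\begin{remark}
Let $f\geq0$ vanish at distance less than $1$ from $M\setminus U$, and let $\bar f(x,y)$ be its mean on the lifted segment from $x$ to $y$, for the Euclidean length. The pairs $(s,t)$ with $|s-t|<1$ that surround a given parameter have measure $1$. Hence \eqref{one} and \eqref{two} give
\begin{equation}\label{mult}
\int_{U^*}\int_{T_x}\bar f(x,y)\,h(x)h(y)\,dv_g(y)\,dv_g(x)=\pi\int_Uf\,d\mu.
\end{equation}
This is our counterpart of the constant multiplicity in \cite{Au}. The same count produces the main term in the next lemma.
\end{remark}

\begin{lemma}\label{line}
Let $I$ be an open interval and let $h>0$ be continuous and integrable on $I$. Let $\varphi\geq0$ be a bounded $1$-Lipschitz function on $\R$ that vanishes at distance less than $1$ from $\R\setminus I$. Set $a=\varphi h$ and $E=\{(s,t)\in I^2:s<t<s+1\}$. Then
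$$Q:=\iint_E\bigl(a(s)^2+a(t)^2\bigr)\frac{\tau(s,t)}{h(s)h(t)}\,ds\,dt\geq\int_I\varphi^2h-\frac25\int_Ih.$$
\end{lemma}

\begin{proof}
On $E$ we set $r=t-s$ and $\kappa=\tau(s,t)/(h(s)h(t))$. We have
$$Q=\iint_E\kappa\,\bigl(a(t)-a(s)\bigr)^2+Q_0,\qquad Q_0=2\iint_E\varphi(s)\varphi(t)\tau(s,t).$$
Let $S=\{\alpha>0,\ \beta>0,\ \alpha+\beta<1\}$. By Fubini's theorem,
$$Q_0=2\int_Ih(z)\iint_S\varphi(z-\alpha)\varphi(z+\beta)\,d\alpha\,d\beta\,dz.$$
Since $\varphi$ is $1$-Lipschitz,
$$\varphi(z-\alpha)\varphi(z+\beta)\geq\varphi(z)^2+\varphi(z)\bigl(\varphi(z-\alpha)+\varphi(z+\beta)-2\varphi(z)\bigr)-\alpha\beta.$$
The triangle $S$ has area $1/2$ and $\iint_S\alpha\beta=1/24$. Therefore
$$Q_0\geq\int_I\varphi^2h-\frac1{12}\int_Ih+2\int_Ia(z)\int_{z-1}^{z+1}(1-|x-z|)\bigl(\varphi(x)-\varphi(z)\bigr)\,dx\,dz.$$
The last integral converges absolutely, and in it $x$ belongs to $I$ whenever $a(z)\neq0$. Grouping the pairs $(z,x)=(s,t)$ and $(z,x)=(t,s)$, we see that the last term equals
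$$-2\iint_E(1-r)\bigl(a(t)-a(s)\bigr)\bigl(\varphi(t)-\varphi(s)\bigr).$$
We now use $\kappa X^2-2XY\geq-Y^2/\kappa$ with $X=a(t)-a(s)$ and $Y=(1-r)(\varphi(t)-\varphi(s))$. As $Y^2\leq r^2(1-r)^2\leq\frac4{27}r$, we obtain
\begin{equation}\label{Q}
Q\geq\int_I\varphi^2h-\frac1{12}\int_Ih-\frac4{27}\iint_E\frac r\kappa.
\end{equation}

To bound the last integral, extend $h$ by $0$ and set $H_-(z)=\int_{z-1}^zh$ and $H_+(z)=\int_z^{z+1}h$. Write $r=\int_s^tdz$ and, for fixed $z$, use the variables $\xi=\int_s^zh$ and $\eta=\int_z^th$. Since $\xi+\eta\geq2\sqrt{\xi\eta}$, we get
$$\iint_E\frac r\kappa\leq\int_I\int_0^{H_-(z)}\!\!\int_0^{H_+(z)}\frac{d\eta\,d\xi}{\xi+\eta}\,dz\leq\int_I2\sqrt{H_-H_+}\leq\int_I(H_-+H_+)\leq2\int_Ih.$$
The lemma follows from \eqref{Q}, because $\frac1{12}+\frac8{27}<\frac25$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Fund}]
By \eqref{one} with $f=1$, the function $h$ is integrable on all the arcs above almost every line. Lemma \ref{line} applies to these arcs, with $\varphi$ extended by $0$ outside $I$. We use \eqref{two} with $G(x,y)=\varphi(x)^2/h(y)^2$, then Lemma \ref{line}, then \eqref{one}:
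$$\int_{U^*}\Area(T_x)\,\varphi(x)^2\,d\mu(x)=\int Q\,d\gamma\geq\pi\int_U\varphi^2\,d\mu-\frac{2\pi}5\mu(U).$$
Since $T_x\subset B_x(1)$, the proof is complete.
\end{proof}

\section{Bound on the maps to spheres}\label{Sspheres}

We use two classical facts of complex analysis. We denote by $|A|$ the Lebesgue measure of $A\subset\C$.
\begin{itemize}
\item A planar Riemann surface is biholomorphic to a domain of the Riemann sphere $\hC$ (Koebe's theorem, see \cite[Ch.~III]{AS}).
\item If $A\subset\C$ is compact, then its Cauchy transform
$$F_A(z)=\frac1\pi\int_A\frac{d^2\zeta}{z-\zeta}$$
is holomorphic on $\hC\setminus A$ and satisfies $\int_{\C\setminus A}|F_A'|^2\leq|A|$. Indeed, outside $A$ the function $F_A'$ is the Beurling transform of the characteristic function of $A$, and this transform is an isometry of $L^2(\C)$ (see \cite[Ch.~V]{Ah}).
\end{itemize}

In this section and the next, a planar surface is identified conformally with a domain of $\hC$. Distances, balls and Lipschitz constants still refer to $g$.

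\begin{lemma}\label{sphere}
Let $(M,g)$ be a complete planar surface, $R>0$ and $0<\delta<1$. Let $K\subset M$ be a compact set, $K\neq\hC$, such that $\Area B_x(R)\leq(1-\delta)\pi R^2$ for all $x\in K$. Let $e:\hC\to\R^3$ be a continuous map with $|e|=L>0$, which is $1$-Lipschitz on $M$ and constant outside $K$. If $e$ has non-zero degree as a map to the sphere of radius $L$, then
$$L\leq2000\,R/\sqrt\delta.$$
\end{lemma}

The proof begins with a centre of mass argument, as in \cite{He} or \cite{BN}. Testing a singular integral on two distant discs is a device from the theory of commutators (see \cite{Hy}).

\begin{proof}
We may assume that $L\geq8R$ and, after a M\"obius transformation, that $K\subset\C$.

Let $e_r(z)$ be the Lebesgue mean of $e$ on the Euclidean disc of centre $z$ and radius $r$, with $e_0=e$. For $r$ in a bounded interval, these maps equal $e(\infty)$ on a fixed neighbourhood of $\infty$. When $r\to\infty$, they converge uniformly to $e(\infty)$. If none of them vanished, then $Le_r/|e_r|$ would deform $e$ into a map that is not onto, contradicting the assumption on the degree. So $e$ has mean $0$ on some closed disc $\Delta_1$, of radius $r>0$. We set $\Delta_2=\Delta_1+4r$.

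At each point, one of the three coordinates of $e$ has absolute value at least $L/2$. So there is a function $u$, equal up to sign to a coordinate of $e$, such that
$$A_2=\Delta_2\cap\{u\geq L/2\}\quad\text{satisfies}\quad|A_2|\geq\pi r^2/6.$$
Since $u\geq-L$ and $u$ has mean $0$ on $\Delta_1$,
$$A_1=\Delta_1\cap\{u\leq L/4\}\quad\text{satisfies}\quad|A_1|\geq\pi r^2/5.$$
We define
$$(\varphi,A,A')=\begin{cases}\bigl((u-3L/8)_+,\,A_1,\,A_2\bigr)&\text{if }u(\infty)\leq3L/8,\\ \bigl((3L/8-u)_+,\,A_2,\,A_1\bigr)&\text{otherwise.}\end{cases}$$
In both cases $\varphi$ is bounded and $1$-Lipschitz on $M$. It vanishes outside $K$ and, since $R\leq L/8$, at distance less than $R$ from $A\cap M$. On $A'$ we have $\varphi\geq L/8$, so that $A'\subset K\setminus A$.

We apply Lemma \ref{Fund} to $U=M\setminus A$ and $F=F_A$. The measure $\mu$ has density $|F_A'|^2$ with respect to the Lebesgue measure, so $\mu(U)\leq|A|$. With the assumption on the balls centred in $K$, this gives
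\begin{equation}\label{hardy}
\delta\,\frac{L^2}{64}\int_{A'}|F_A'|^2\leq\delta\int_U\varphi^2\,d\mu\leq\frac25R^2|A|.
\end{equation}
For $z\in A'$ and $\zeta\in A$, the number $z-\zeta$ is within $2r$ of $4r$ or of $-4r$. Its modulus is at most $6r$ and its angle with the real axis is at most $\pi/6$. Hence ${\rm Re}\,(z-\zeta)^{-2}\geq1/(72r^2)$, and $|F_A'|\geq|A|/(72\pi r^2)$ on $A'$. Since $|A||A'|\geq(\pi r^2)^2/30$, inequality \eqref{hardy} yields
$$\delta L^2\leq\frac25\cdot30\cdot64\cdot72^2\,R^2<2000^2R^2.\qedhere$$
\end{proof}

\section{Bound on the width}\label{Swidth}

We cover $M$ by the components of thin annuli around a point, as Gromov and Lawson do for $3$-manifolds \cite{GL}. A component of large diameter produces a map of non-zero degree to a large sphere. A relation of this kind for metrics on the $2$-sphere is proved in \cite{Gu4}.

\begin{lemma}\label{annulus}
Let $(M,g)$ be a complete planar surface, $o\in M$ and $\rho=d(o,\cdot)$. Let $R,w>0$ and $0<\delta<1$. Let $c$ be a path from $p$ to $q$ along which $|\rho-\rho(p)|\leq w$, and set $D=d(p,q)$. If $\Area B_x(R)\leq(1-\delta)\pi R^2$ for all $x\in B_p(D)$, then
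$$D\leq3w+5\cdot10^4R/\sqrt\delta.$$
\end{lemma}

\begin{proof}
Assume that $D>3w$, and consider the $\sqrt2$-Lipschitz map
$$P=(X,Y)=\bigl(\rho(p)-\rho,\ d(p,\cdot)\bigr):M\to\R^2.$$
Let $\Gamma$ be the loop formed by a minimizing geodesic from $o$ to $p$, the path $c$, and a minimizing geodesic from $q$ to $o$. The map $P$ sends these three pieces into the half-planes
$$\{Y\leq X\},\qquad\{X\leq w\},\qquad\{X+Y\geq D-w\}$$
respectively. For the third piece, note that its point at distance $t$ from $q$ satisfies $X\geq t-w$ and $Y\geq D-t$.

The complement of these half-planes is an open right isosceles triangle, contained in $\{Y<D\}$, whose hypotenuse has length $D-3w$. Its inradius is $\frac{\sqrt2-1}2(D-3w)$, so it contains a closed disc $\Delta$ of radius $b=(D-3w)/5$. Each piece of $P\circ\Gamma$ can be deformed linearly, within its half-plane, to the corresponding side of the triangle. Hence $P\circ\Gamma$ has winding number $\pm1$ around $\Delta$.

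The set $K=P^{-1}(\Delta)$ is compact, is contained in $B_p(D)$ and does not meet $\Gamma$. We put $\Gamma$ in general position in $M\setminus K$ and resolve its crossings. This gives finitely many smooth Jordan curves in $M\setminus K$, whose sum is homologous to $\Gamma$ there. The image by $P$ of one of them, say $J$, has non-zero winding number around $\Delta$. Let $\Omega$ be one of the two discs bounded by $J$ in $\hC$.

Let $\sigma$ be the map from $\R^2$ to the sphere of radius $b/\pi$ in $\R^3$ which is the exponential map at the north pole on $\Delta$ (with the centre of $\Delta$ as origin) and which sends the rest of the plane to the south pole. It is $1$-Lipschitz. Define $e:\hC\to\R^3$ by $e=\sigma\circ P/\sqrt2$ on $\Omega\cap M$, and let $\sqrt2\,e$ be the south pole elsewhere. This map is continuous, and it is constant outside $K$, in particular near $J$. So it is locally $1$-Lipschitz on $M$, hence $1$-Lipschitz.

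Up to sign, the degree of $e$ is the winding number of $P\circ J$. To see this, interpolate linearly between $P$ and the constant $(0,D)$ outside a large ball containing $J$ and $B_p(D)$. The modified values lie in $\{Y\geq D\}$, so $P^{-1}(\Delta)$ and $e$ do not change. Now $P$ extends continuously to $\overline\Omega$, and its degree over the centre of $\Delta$ is the winding number of its boundary values.

Lemma \ref{sphere} applies with $L=b/(\pi\sqrt2)\geq(D-3w)/25$, and gives the result.
\end{proof}

For $w>0$, let $\mathcal U_w$ be the family of the connected components of the open sets $\{|\rho-jw/2|<w/2\}$, $j=0,1,2,\dots$ It covers $M$, and no three of its members have a common point. Each member is path connected, and $\rho$ oscillates by at most $w$ on it.

\begin{proof}[Proof of Theorem \ref{Width}]
By Lemma \ref{annulus}, the members of $\mathcal U_w$ have diameter at most $3w+5\cdot10^4R/\sqrt\delta$. Let $w$ tend to $0$.
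\end{proof}

\begin{proof}[Proof of Corollary \ref{Bonnet}]
The function $V_M$ is non-decreasing and $A_k$ is constant beyond $\pi/\sqrt k$. So we may assume that $t=\sqrt kR/2\leq\pi/2$. Then
$$\frac{A_k(R)}{\pi R^2}=\Bigl(\frac{\sin t}t\Bigr)^2\leq\frac{\sin t}{t}\leq1-\frac{t^2}6+\frac{t^4}{120}\leq1-\frac{t^2}9,$$
and Theorem \ref{Width} applies with $\delta=kR^2/36$.
\end{proof}

\section{Bounds on the area of balls}

\begin{proof}[Proof of Theorem \ref{Main}]
Suppose that for some $R>0$ and $0<\delta<1$ we have $\Area B_x(R)\leq(1-\delta)\pi R^2$ for all $x$ outside a ball $B_o(r_0)$. We have to show that $\Wid(M)<\infty$.

Assume first that $M$ is planar, and set $D=4+5\cdot10^4R/\sqrt\delta$. A member of $\mathcal U_1$ of diameter greater than $D$ contains two points $p,q$ at distance exactly $D$. By Lemma \ref{annulus}, the ball $B_p(D)$ must meet $B_o(r_0)$, so this member lies in $B_o(r_0+D+1)$. The diameters of the members of $\mathcal U_1$ are therefore bounded.

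In general, $M$ is the connected sum of a closed surface and a planar surface $M'$. Choose a complete metric on $M'$ and compact subsurfaces $N\subset M$, $N'\subset M'$ such that the closures of $M\setminus N$ and $M'\setminus N'$ are isometric as Riemannian manifolds. The bound on the areas holds in $M'$ outside a compact set. So $M'$ has a cover by open sets of diameter at most some $W<\infty$, without triple intersections. The members at distance greater than $W$ from $N'$ are also open subsets of $M$ of diameter at most $W$. We remove $N'$ from the union of all the other members and add $N$, which gives a single bounded open subset of $M$. The resulting cover of $M$ has no triple intersections, hence $\Wid(M)<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Cover}]
A large surface is not compact. If its fundamental group is finite, then it is a plane and Theorem \ref{Main} applies. So we may assume that $\pi_1(M)$ is infinite. Then $\widetilde M$ is a plane and has a deck transformation $\alpha$ of infinite order. We fix $o\in\widetilde M$ and set $\rho=d(o,\cdot)$ and $l=d(o,\alpha o)$.

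Suppose that $V_{\widetilde M}(R)<\pi R^2$. By Lemma \ref{annulus}, there is $W<\infty$ such that every path along which $\rho$ oscillates by at most $1$ has diameter at most $W$.

Let $r>1$. Choose a smooth function within $1/4$ of $\rho$, and a regular value of it within $1/4$ of $r$. The corresponding level set is a finite union of disjoint Jordan curves. It lies in $\{|\rho-r|\leq1/2\}$ and separates $o$ from infinity. So one of these curves, say $c$, encloses $o$, and it has diameter at most $W$.

The two broken geodesics through the points $(\alpha^io)_{i\geq0}$ and $(\alpha^{-j}o)_{j\geq0}$ are unbounded, so both meet $c$. Hence there are $i,j\geq0$ such that $\alpha^io$ and $\alpha^{-j}o$ are within $l$ of $c$. It follows that
$$d(o,\alpha^{i+j}o)\leq W+2l\qquad\text{and}\qquad(i+1)\,l\geq r-1/2.$$
Letting $r$ tend to infinity, we find infinitely many points of the orbit of $o$ in a fixed ball. This is impossible, because the action is properly discontinuous.
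\end{proof}

\end{document}
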